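\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\sR}{\mathsf R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[Universality of K\"ahler-Einstein metrics]
{Universality of K\"ahler-Einstein metrics on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 32Q20, 53C25; Secondary: 14J45, 32W20, 53C40}
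\keywords{K\"ahler-Einstein metric, $\mathbb Q$-Fano variety, totally geodesic submanifold, asymptotic expansion.}

\begin{abstract}
Let $(M,g)$ be a closed connected Riemannian manifold. We show that $g$ is a $C^\infty$-limit of metrics for which $M$ is a totally geodesic submanifold of a K\"ahler-Einstein Fano manifold. The proof rests on a class of $\mathbb Q$-Fano varieties with an action of ${\rm O}(N)$, which are in general far from spherical. For large $N$ we prove that a finite dimensional stability condition gives a K\"ahler-Einstein metric on them, and we compute this metric to all orders in $1/N$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a $\mathbb Q$-Fano variety. A \emph{K\"ahler-Einstein metric} on $X$ is a closed positive $(1,1)$-current $\omega$ with bounded local potentials which is a smooth K\"ahler metric on the regular locus $X_{\rm reg}$ and satisfies
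\begin{align}\label{KE}
\Ric(\omega)=\lambda\omega
\end{align}
there, for some constant $\lambda>0$. We do not normalize $\lambda$. Equation \eqref{KE} is solvable precisely when $X$ is K-polystable (cf. \cite{CDS,Ti,Be,Xu}). On varieties with many symmetries this condition can be checked. Wang-Zhu \cite{WZ} treated toric manifolds and Delcroix \cite{De} spherical ones. Building on Han-Li \cite{HL}, Li-Li-Wang \cite{LLW} proved that on any $\mathbb Q$-Fano spherical variety the existence of a solution of \eqref{KE}, or of any of its weighted versions, is decided by a barycenter of the moment polytope.

These criteria do not say what the metric looks like. It is known on homogeneous spaces and in some cases where \eqref{KE} becomes an ordinary differential equation \cite{KS}. Already for complete intersections, where there are many existence results (cf. \cite{AGP,CDG}), there is no formula. In particular the Fubini-Study metric is Einstein only on linear spaces and quadrics \cite{Ha}. So it is natural to ask which geometries occur inside K\"ahler-Einstein Fano manifolds. One way to make this precise is to ask for their totally geodesic submanifolds, since the curvature and the geodesics of such a submanifold are those of the ambient space.

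Local versions of this question are well studied. A real analytic metric of constant scalar curvature occurs on a totally geodesic hypersurface of an Einstein manifold (Koiso \cite{Ko}). A closed oriented analytic $3$-manifold is the real locus of a Ricci-flat K\"ahler threefold (Bryant \cite{Br}), and an analytic K\"ahler manifold is totally geodesic in a Ricci-flat K\"ahler manifold (Feix \cite{Fe}, Bielawski \cite{Bi}). In these results the ambient space is a small, incomplete neighbourhood of the submanifold. Real loci of compact K\"ahler-Einstein manifolds are considered in \cite{Cl}, where the question is when they are themselves Einstein. On a Fano manifold the solution of \eqref{KE} is unique up to automorphisms and scaling \cite{BM}, so there are no Cauchy data to choose. Nevertheless we prove:

\begin{thm}\label{main}
Let $(M,g)$ be a closed connected Riemannian manifold, $l\in\mathbb N$ and $\epsilon>0$. Then there are a smooth Fano manifold $X$, a K\"ahler-Einstein metric $g_X$ on $X$, and a totally geodesic embedding $\iota:M\to X$ such that
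$$\|\iota^*g_X-g\|_{C^l(M,g)}<\epsilon.$$
If $M$ is stably parallelizable, then $X$ can be taken to be a complete intersection of quadrics in a projective space.
\end{thm}

\begin{rem}
The approximation cannot be removed, because Einstein metrics and their totally geodesic submanifolds are real analytic. The dimension of $X$ and the Einstein constant depend on $(M,g)$, $l$ and $\epsilon$. Every non-empty open condition on metrics is realized exactly. For example, every closed manifold that admits a metric of negative sectional curvature occurs, with such a metric, as a totally geodesic submanifold of a closed Einstein manifold of positive scalar curvature.
\end{rem}

To prove Theorem \ref{main} one has to compute a K\"ahler-Einstein metric on varieties whose equations are complicated enough to encode $(M,g)$. Let
$$V=\bigoplus\nolimits_\nu\Mat_{m_\nu\times\kappa_\nu}(\C),\qquad \kappa_\nu<m_\nu,\qquad m=\dim V,$$
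and let $q=(q_1,\dots,q_r)$ be linearly independent real quadratic forms on $V$ whose span is invariant under $\mathbb G=\prod_\nu{\rm GL}(\kappa_\nu,\C)$. We call $q$ a \emph{system of quadrics}. The product $\mathbf{Gr}_N=\prod_\nu\Gr(\kappa_\nu,m_\nu N)$ is the quotient by $\mathbb G$ of an open subset of $V^N$. Put
\begin{align}\label{XN}
X_N(q)=\{[y_1,\dots,y_N]\in\mathbf{Gr}_N\mid q(y_1)+\dots+q(y_N)=0\}.
\end{align}
Thus $X_1(q)\subset X_2(q)\subset\cdots$, and ${\rm O}(N)$ acts on $X_N(q)$. These varieties are usually singular. Let $\omega_0$ be the standard metric of $\mathbf{Gr}_N$ with $\Ric(\omega_0)=N\omega_0$. In Section 2 we define when $q$ is \emph{stable} and \emph{balanced}, the linear changes of coordinates $q^\beta$, an explicit $(1,1)$-form $\theta$, and an explicit convex function $\sigma$ of the Gram matrix $G$ of $(y_1,\dots,y_N)$. The singular locus is $\{\sigma=+\infty\}$. We write $dd^c=\sqrt{-1}\partial\bar\partial$.

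\begin{thm}\label{expansion}
Let $q$ be a stable and balanced system of quadrics. There are functions $u_0^\beta,u_1^\beta,\dots$ of $G$, independent of $N$ and smooth in $(\beta,G)$ where $\sigma<+\infty$, with the following property. Fix $l\in\mathbb N$, $R>0$ and $N_0\geq2m$. For all large $N$ there is $\beta_N=O(1/N)$ such that $X_N(q^{\beta_N})\cong X_N(q)$ is a $\mathbb Q$-Fano variety with a K\"ahler-Einstein metric
$$\omega=\omega_0+\frac1N(dd^cu-\theta),\qquad\Ric(\omega)=N\omega.$$
The function $u$ is invariant under ${\rm O}(N)$ and complex conjugation, and
\begin{align}\label{exp-eq}
\Big\|u-\sum_{i=0}^lN^{-i}u_i^{\beta_N}\Big\|_{C^l(X_{N_0}(q^{\beta_N})\cap\{\sigma\leq R\})}=O(N^{-l-1}).
\end{align}
\end{thm}

Each $u_i^\beta$ is obtained from the previous ones by one integration, see \eqref{J} and \eqref{u0}. In particular $\omega$ converges smoothly to $\omega_0$ along the part of $X_1(q)$ which is cut out transversally, although $X_1(q)$ need not be Fano.

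The starting point is the fibre product construction of \cite{HL}, worked out for spherical varieties in \cite[Section 3.2]{LLW}, in which a polynomial weight records additional dimensions. Here the additional dimensions give the weight $(\det G)^{(N-2m-1)/2}$ on a fixed convex body, and the balancing condition takes the place of the barycenter condition. As $N\to+\infty$, equation \eqref{KE} degenerates to a linear transport equation along the rays of this body. We solve it to all orders and then correct the formal solution, a scheme familiar from \cite{Do,Fi}. The difficulty is that the dimension grows and the varieties are singular, while the estimate is needed at boundary points of the body, where the weight vanishes to high order. We deal with this by a barrier function, a Chern-Lu estimate in which the terms of order $N$ cancel, and a Liouville theorem for the Ornstein-Uhlenbeck operator.

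The paper is organized as follows. In Section 2 we describe the varieties \eqref{XN} and their Monge-Amp\`ere operator. Section 3 gives the formal solution and Section 4 the a priori estimates. Theorem \ref{expansion} is proved in Section 5. In Section 6 we encode a Riemannian manifold by a stable and balanced system and prove Theorem \ref{main}. The Appendix contains a derivative estimate and a lemma on smoothings.

\section{The varieties $X_N(q)$}

\subsection{Stable and balanced systems}
The group $\mathbb G$ and its subgroup $K=\prod_\nu{\rm U}(\kappa_\nu)$ act on $V$ from the right. The commutant of $\mathbb G$ is $\mathfrak h=\bigoplus_\nu\mathfrak{gl}(m_\nu,\C)$, acting from the left. Let $\mathfrak p\subset\mathfrak h$ consist of the tuples of real symmetric traceless matrices. For $\beta\in\mathfrak p$ set $q^\beta=q\circ e^\beta$. Write $q_i(y)=y^{t}A_iy$ with real symmetric $m\times m$ matrices $A_i$. Only the span of the $q_i$ matters, so we may assume $\tr(A_iA_j)=\delta_{ij}$. Define $b(q)\in\mathfrak p^*$ by
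$$b(q)(\eta)=\sum\nolimits_i\tr(\eta A_i^2).$$

\begin{defi}
The system $q$ is \emph{balanced} if $b(q)=0$. It is \emph{stable} if every element of $\mathfrak h$ which preserves the span of the $q_i$ is a tuple of scalar matrices.
\end{defi}

We only use the word stable for systems close to a balanced one, where it agrees with stability in geometric invariant theory.

\begin{lem}\label{balance}
Let $q$ be stable and balanced. Then the derivative $L:\mathfrak p\to\mathfrak p^*$ of $\beta\mapsto b(q^\beta)$ at $0$ is invertible. If $q'$ is a system close to $q$, then $q'^{\beta}$ is stable and balanced for some $\beta$, which tends to $0$ as $q'\to q$.
\end{lem}

\begin{proof}
For $\eta\in\mathfrak p$ put $f(t)=\log|e^{t\eta}\cdot(A_1\wedge\dots\wedge A_r)|^2$. Then $f'(t)=4b(q^{t\eta})(\eta)$. As $\eta$ acts by a symmetric operator, $f''(0)>0$ unless $A_1\wedge\dots\wedge A_r$ is an eigenvector. By stability this only happens for $\eta=0$. The second claim follows from the implicit function theorem and the semicontinuity of the dimension of stabilizers.
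\end{proof}

\subsection{The body of Gram matrices}
In the rest of this section $q$ is any system. Write $X=X_N(q)$, $n=\dim X$, $Q(y)=\sum_jq(y_j)$ and $\mathcal C=Q^{-1}(0)\subset V^N$. The metric $\omega_0$ is the K\"ahler reduction of $dd^c|y|^2$ by $K$ at the level
\begin{align}\label{level}
\sum\nolimits_j(y_j^\nu)^*y_j^\nu=m_\nu I\quad\text{for all }\nu.
\end{align}
We always represent points of $\mathbf{Gr}_N$ by solutions of \eqref{level}. The tangent space of $X$ at a regular point is then isometric to
\begin{align}\label{tangent}
T_y=\Big\{\eta\in V^N\ \Big|\ dQ_y(\eta)=0,\ \sum\nolimits_j(y_j^\nu)^*\eta_j^\nu=0\text{ for all }\nu\Big\}.
\end{align}
The map $Q$ is a section of a homogeneous vector bundle on $\mathbf{Gr}_N$. Let $\theta$ be the curvature form of its determinant. On $T_y$ it is given by $\sum_j\langle\Theta\eta_j,\eta_j\rangle$, where $\Theta\in\mathfrak h$ is a tuple of non-negative scalars independent of $N$.

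The \emph{Gram matrix} of $y$ is
$$G(y)=(H,S)=\Big(\sum\nolimits_jy_jy_j^*,\ \sum\nolimits_jy_jy_j^t\Big),$$
where $y_j$ is regarded as a vector in $\C^m$. Equivalently, it is the real symmetric $2m\times2m$ matrix $\sum_jy_j\otimes y_j$, with $y_j\in\R^{2m}$. Positivity and determinant of $G$ refer to this matrix. The equations \eqref{level} and $Q_i=\tr(A_iS)=0$ define an affine space $\cA$ of pairs $(H,S)$. Let
$$\cK=\{G\in\cA\mid G\geq0\}.$$
This compact convex body does not depend on $N$, and $G_0=(I,0)$ is an interior point. For $N\geq2m$, the ${\rm O}(N)$-invariant functions on $X$ are the $K$-invariant functions on $\cK$. We call a function \emph{invariant} if it is moreover invariant under complex conjugation. Set
$$z=G-G_0,\qquad\sR=z\cdot D,$$
so that $\sR$ is the radial vector field of $\cA$, and let $|z|$ be the Hilbert-Schmidt norm. By Schur's lemma, the invariant linear functions of $z$ are the functions $\tr(\eta H)$, $\eta\in\mathfrak p$. We identify them with elements of $\mathfrak p^*$ by restriction to $\mathfrak p\times\{0\}$.

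Up to a constant, the Gram matrix of $dQ_1,\dots,dQ_r$ is $\Gamma_{ij}(G)=\tr(A_iHA_j)$, and $\Gamma(G_0)=I$. Define
$$\sigma=-\log\det\Gamma,\qquad\cK^\circ=\{G\in\cK\mid\sigma<+\infty\}.$$
The set $\cK^\circ$ is convex, $\sigma$ is bounded below on it, and $D\sigma(G_0)=-b(q)$. By the inequality of arithmetic and geometric means,
\begin{align}\label{radial}
\sR\sigma=\tr\Gamma^{-1}-r\geq r(e^{\sigma/r}-1).
\end{align}

\begin{lem}\label{fano}
Fix $p\geq1$. For large $N$, the scheme $X$ is a Gorenstein $\mathbb Q$-Fano variety with $X_{\rm reg}=\{\sigma<+\infty\}$, and $e^\sigma\in L^p(X,\omega_0^n)$. On $X_{\rm reg}$ it holds
\begin{align}\label{adjunction}
\Ric(\omega_0|_X)=N\omega_0-\theta+dd^c\sigma.
\end{align}
\end{lem}

\begin{proof}
The map $dQ_y$ is onto if $y_1,\dots,y_N$ span $V$, and this fails only in codimension $N-m+1$. Hence the cone $\mathcal C$ is a normal complete intersection, and $X$ is a normal Gorenstein variety. The description of $X_{\rm reg}$ is the Jacobian criterion. Formula \eqref{adjunction} is the adjunction formula, and $N\omega_0-\theta>0$ represents $2\pi c_1(X)$.

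By the coarea formula, $e^\sigma\omega_0^n$ is a constant multiple of the image in $X$ of the Lebesgue measure of $V^N$, conditioned on \eqref{level} and $Q=0$. The Gram map sends Lebesgue measure to a multiple of the Wishart measure $(\det G)^{(N-2m-1)/2}dG$, and the conditions are affine in $G$. Thus, for $K$-invariant $f\geq0$,
$$\int_Xf(G)\,e^\sigma\omega_0^n=c_N\int_\cK f(G)(\det G)^{(N-2m-1)/2}dG.$$
Since $\Gamma\geq\lambda_{\min}(H)I$, we have $e^\sigma\leq C(\det G)^{-r}$ on $\cK$. This gives the integrability. In particular the adapted measure $e^\sigma\omega_0^n$ has finite mass, so $X$ is klt.
\end{proof}

\subsection{The Monge-Amp\`ere operator}
For a function $u$ on $X$ put
$$\omega_u=\omega_0+\frac1N(dd^cu-\theta),\qquad\cM(u)=\log\frac{\omega_u^n}{\omega_0^n}+\tr\Theta.$$
The symbol $\omega_0$ keeps its previous meaning. By \eqref{adjunction}, the metric $\omega_u$ satisfies $\Ric(\omega_u)=N\omega_u$ if
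\begin{align}\label{KE-u}
\cM(u)+u-\sigma={\rm const}.
\end{align}
A function on $\cK^\circ$ is called smooth if it extends smoothly to a neighbourhood in $\cA$.

\begin{prop}\label{operator}
For smooth invariant $u$ on $\cK^\circ$ we have
\begin{align}\label{M-eq}
\cM(u)=-\sR u+\frac1N\,\mathcal E\Big(\frac1N,G,Du,D^2u\Big).
\end{align}
Here $\mathcal E$ does not depend on $N$. On each compact set of $(G,Du,D^2u)$ with $G\in\cK^\circ$, it is smooth for $1/N$ in a neighbourhood of $0$. At $1/N=0$ the matrix $\partial\mathcal E/\partial u_{ij}=a^{ij}(G)$ depends only on $G$, and $a^{ij}(G_0)$ is positive definite. Moreover, with $C$ independent of $N$:
\begin{itemize}
\item[(1)] $\pm dd^cu\leq C(|Du|+|D^2u|)\,\omega_0$;
\item[(2)] The form $\rho=\theta-dd^c\sigma$ is semipositive. At each point of $X_{\rm reg}$ with $\sigma\geq1$, it has at least $N-2m$ eigenvalues $\geq C^{-1}e^{\sigma/r}$ with respect to $\omega_0$.
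\end{itemize}
\end{prop}

\begin{proof}
Extend $u$ to a function $U$ of all pairs $(H,S)$ near $\cK^\circ$ as follows. Project $S$ linearly to $\{\tr(A_iS)=0\}$, move the result to $\cA$ by the unique positive Hermitian element of $\mathbb G$ which does so, and apply $u$. On $\mathcal C$, the function $U\circ G$ is the pull-back of $u$. The $2$-jet of $U$ at a point of $\cK^\circ$ is linear in that of $u$. Let $U_H$ be the Hermitian matrix $\partial U/\partial H$, and put
$$Z(\eta)=\Big(\sum\nolimits_j\eta_jy_j^*,\ \sum\nolimits_j\eta_jy_j^t\Big)\in\C^{2m^2}.$$
By the chain rule, the Hermitian form of $dd^cu$ on $T_y$ is
\begin{align}\label{levi}
\sum\nolimits_j\langle U_H\eta_j,\eta_j\rangle+\langle BZ(\eta),Z(\eta)\rangle,
\end{align}
where the Hermitian matrix $B$ is linear in $D^2U$. This proves (1). Since $U$ is invariant under scaling, $DU(G)=0$, and therefore
\begin{align}\label{trace}
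\tr U_H=DU(G_0)=DU(G_0-G)=-\sR u.
\end{align}
Here $DU(\cdot)$ denotes the directional derivative at the point $G$.

Let $P=I+(U_H-\Theta)/N$, and let $\mathbf P$ act on $V^N$ as $P$ on each factor. By \eqref{tangent}, $T_y=\ker Z_1$, where $Z_1$ is $Z$ followed by a constant linear map, and $Z_1$ is onto if $\sigma<+\infty$. The restriction of the form $\mathbf P$ to $T_y$ has determinant $\det\mathbf P\cdot\det(Z_1\mathbf P^{-1}Z_1^*)/\det(Z_1Z_1^*)$ and inverse
$$\mathbf P'=\mathbf P^{-1}-\mathbf P^{-1}Z_1^*(Z_1\mathbf P^{-1}Z_1^*)^{-1}Z_1\mathbf P^{-1}.$$
Hence
$$\frac{\omega_u^n}{\omega_0^n}=(\det P)^N\,\frac{\det(Z_1\mathbf P^{-1}Z_1^*)}{\det(Z_1Z_1^*)}\,\det\Big(I+\frac1NBZ\mathbf P'Z^*\Big).$$
The matrix $Z\mathbf P^{-1}Z^*$ has fixed size and is bilinear in $P^{-1}$ and $G$, with coefficients independent of $N$. So the last two factors are smooth functions of $(1/N,G,Du,D^2u)$, equal to $1$ at $1/N=0$. With \eqref{trace} this gives \eqref{M-eq}. Up to a positive constant, $a^{ij}$ is the matrix of inner products of the differentials of the coordinates of $\cA$, restricted to $T_y$. The Gram map is a submersion over $G_0$, and it kills the $K$-orbit directions because $K$ fixes $G_0$. So it maps $T_y$ onto the tangent space of $\cA$, and $a^{ij}(G_0)>0$.

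The bisectional curvature of $\mathbf{Gr}_N$ is non-negative. By the Gauss equation, $\Ric(\omega_0|_X)\leq N\omega_0$, which is $\rho\geq0$. Now take $u=-\sigma$. By \eqref{trace}, $U_H$ has an eigenvector $a$ with eigenvalue at least $\sR\sigma/m$. The vectors $\eta_j=c_ja$ with $\sum c_jy_j=\sum c_j\bar y_j=0$ form a subspace of $\ker Z\subset T_y$ of dimension at least $N-2m$. We get (2) from \eqref{levi} and \eqref{radial}.
\end{proof}

\section{The formal solution}

Until the end of Section 5, $q$ is stable and balanced. We work on $X=X_N(q^\beta)$ with $|\beta|\leq\beta_0$, where by Lemma \ref{balance} we choose $\beta_0>0$ so that
\begin{align}\label{beta0}
|\beta-L^{-1}b(q^\beta)|\leq\tfrac14|\beta|\quad\text{for }|\beta|\leq\beta_0.
\end{align}
All objects of Section 2 depend smoothly on $\beta$, and we omit $\beta$ from the notation.

\begin{lem}\label{formal}
There are smooth invariant functions $u_i$ on $\cK^\circ$ and $b_i\in\mathfrak p^*$, with $b_0=b(q^\beta)$, such that $u=\sum_iN^{-i}u_i$ satisfies
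\begin{align}\label{formal-eq}
\cM(u)+u-\sigma=\sum\nolimits_iN^{-i}b_i
\end{align}
as a formal power series in $1/N$.
\end{lem}

\begin{proof}
Let $f$ be smooth and invariant on $\cK^\circ$ with $Df(G_0)=0$. As $\cK^\circ$ is convex,
\begin{align}\label{J}
(\mathcal Jf)(G_0+z)=f(G_0)-\int_0^1\frac{f(G_0+sz)-f(G_0)}{s^2}\,ds
\end{align}
is a smooth invariant function on $\cK^\circ$. Integration by parts gives $\mathcal Jf-\sR\mathcal Jf=f$. By \eqref{M-eq}, the coefficient of $N^{-i}$ in \eqref{formal-eq} reads $u_i-\sR u_i=f_i+b_i$. Here $f_0=\sigma$, and for $i\geq1$, $f_i$ is a smooth invariant function determined by $u_0,\dots,u_{i-1}$. Take $b_i=-Df_i(G_0)$ and $u_i=\mathcal J(f_i+b_i)$.
\end{proof}

For $\beta=0$ the first term is
\begin{align}\label{u0}
u_0(G)=\int_0^1\log\det\big((1-s)I+s\Gamma(G)\big)\frac{ds}{s^2}.
\end{align}

Let $l\geq3$, $R$ and $N_0$ be as in Theorem \ref{expansion}. By \eqref{radial} we can fix $\sigma_0\geq R+2$ so that
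\begin{align}\label{sigma0}
\sR\sigma\geq10\sigma\quad\text{on }\{\sigma\geq\sigma_0\}.
\end{align}
Let $k\geq l$ be an integer, to be fixed in Lemma \ref{high}, and put $\delta=N^{-k}$. From now on, constants $C$ may depend on $q,\sigma_0,N_0,k$, but not on $N$ or $\beta$, and $N$ is large in terms of these data.

Take a smooth function $\chi$ on $\R$ which is $1$ on $(-\infty,\sigma_0+2]$ and $0$ on $[\sigma_0+3,+\infty)$. Define
$$\hat u=\chi(\sigma)\sum_{i=0}^kN^{-i}u_i,\qquad\hat b=\sum_{i=0}^kN^{-i}b_i,\qquad E=\cM(\hat u)+\hat u-\sigma-\hat b.$$
The function $\hat u$ is bounded in every $C^j(\cK)$. As $n\leq mN$, Proposition \ref{operator} (1) gives $|\cM(\hat u)|\leq C$. So there is a constant $D_0\geq1$ such that
\begin{align}\label{error}
\|E\|_{C^1(\cK\cap\{\sigma\leq\sigma_0+1\})}\leq C\delta/N,\qquad|E|\leq D_0\sigma\quad\text{on }\{\sigma\geq\sigma_0\}.
\end{align}

\section{The a priori estimates}

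\subsection{An auxiliary equation}
We look for a solution of \eqref{KE-u} of the form $\hat u+w$. The size of $w$ will be measured by a weight which is very small on $\{\sigma\leq\sigma_0\}$ and tends to $+\infty$ at the singular locus. Put
$$W_1=\delta(1+N|z|^2)+D_1(\sigma-\sigma_0)_+^{2k},\qquad W_2=D_0\sigma,\qquad D_1=D_0(\sigma_0+1),$$
and
$$W=\begin{cases}W_1,&\sigma\leq\sigma_0,\\ \min(W_1,W_2),&\sigma_0\leq\sigma\leq\sigma_0+1,\\ W_2,&\sigma\geq\sigma_0+1.\end{cases}$$
We have $W_1<W_2$ at $\sigma=\sigma_0$ and $W_1>W_2$ at $\sigma=\sigma_0+1$. Hence $W$ is continuous, and at each point one of the $W_i$ touches it from above.

For an invariant function $v$ with $|v|\leq W$, consider the equation
\begin{align}\label{aux}
\cM(\hat u+w)-\cM(\hat u)+E=w-2v.
\end{align}
For $u=\hat u+w$ it reads
\begin{align}\label{aux-MA}
\omega_u^n=e^{u}\,e^{\sigma-2v-2\hat u+\hat b-\tr\Theta}\,\omega_0^n.
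\end{align}
By Lemma \ref{fano} the density lies in $L^2$. By \cite[Theorem 4.1]{EGZ} there is a unique bounded solution with $\omega_u\geq0$, and it is invariant by uniqueness.

Let $\ell=\ell(w)$ be the $L^2$-projection of $w$ to the affine functions, taken with respect to Lebesgue measure on the ball $\{|z|\leq N^{-1/2}\}\subset\cK$. Its linear part $\ell'$ lies in $\mathfrak p^*$.

\emph{In the rest of this section $w$ is a bounded solution of \eqref{aux} with}
\begin{align}\label{homotopy}
v=\tau(w-\ell),\qquad0\leq\tau\leq1,\qquad|v|\leq W.
\end{align}
Constants will not depend on $\tau$. With $t=2\tau-1\in[-1,1]$ and $u=\hat u+w$, the equation becomes
\begin{align}\label{twisted}
\cM(u)=\sigma-tu+F,\qquad F=(t-1)\hat u+\hat b+2\tau\ell.
\end{align}
By \cite[Theorem B.1]{BBEGZ} and the Evans-Krylov theorem, $\omega_u$ is a smooth K\"ahler metric on $X_{\rm reg}$. By \eqref{adjunction},
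\begin{align}\label{ricci}
\Ric(\omega_u)=tN\omega_u+(1-t)(N\omega_0-\theta)-dd^cF.
\end{align}

\subsection{The $C^0$-estimate}

\begin{prop}\label{C0}
We have $|w|\leq\frac34W+C\delta$. Consequently
\begin{align}\label{ell}
|\ell|\leq C\delta(1+\sqrt N|z|),\qquad|\ell'|\leq C\delta\sqrt N,\qquad|u|\leq C+D_0\sigma_+,
\end{align}
and $F$ is bounded in every $C^j(\cK)$.
\end{prop}

\begin{proof}
As $w$ is bounded, $w-\frac34W$ attains its maximum at a point $x\in X_{\rm reg}$. Let $W_i$ touch $W$ from above at $x$. Then $dd^cw\leq\frac34dd^cW_i$ at $x$. Write $\mathcal D=\cM(\hat u+w)-\cM(\hat u)$, so that
\begin{align}\label{w-eq}
w=2v+E+\mathcal D.
\end{align}
The minimum of $w+\frac34W$ is treated in the same way, with all signs reversed. The one asymmetric step is indicated in \emph{Case-3}.

\emph{Case-1. $i=1$.} Then $s=(\sigma-\sigma_0)_+\leq1$, and $W_1$ is bounded in $C^2$ on $\{\sigma\leq\sigma_0+1\}$. By \eqref{M-eq},
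$$\mathcal D\leq\cM(\hat u+\tfrac34W_1)-\cM(\hat u)\leq-\tfrac34\sR W_1+C\delta+CN^{-1}s^{2k-2}.$$
By \eqref{sigma0}, $\sR W_1\geq2W_1-2\delta+8D_1s^{2k}$. By Young's inequality, $CN^{-1}s^{2k-2}\leq s^{2k}+C'\delta$. Hence $\mathcal D\leq-\frac32W_1+C\delta$, and \eqref{w-eq}, \eqref{error} give $w\leq\frac12W+C\delta$ at $x$.

If $i=2$, then $\sigma>\sigma_0$ at $x$. We claim that $\mathcal D\leq-4D_0\sigma$, so that $w(x)<0$ by \eqref{w-eq} and \eqref{error}. The number $\sigma_1$ below is chosen in \emph{Case-3}, independently of $N$.

\emph{Case-2. $i=2$ and $\sigma\leq\sigma_1$.} By \eqref{M-eq} and \eqref{sigma0}, $\mathcal D\leq-\frac{15}2D_0\sigma+O(1/N)$.

\emph{Case-3. $i=2$ and $\sigma\geq\sigma_1$.} At the maximum point, $\omega_u\leq(1+C/N)\omega_0-\frac{3D_0}{4N}\rho$. Using $\log\det\leq\tr-n$ and Proposition \ref{operator} (2), we get
$$\mathcal D\leq C-C^{-1}e^{\sigma/r}.$$
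At the minimum point of $w+\frac34W$ we have instead $\omega_u\geq(1-C/N)\omega_0+\frac{3D_0}{4N}\rho$, so
$$\mathcal D\geq-C+\frac N2\log\Big(1+\frac{e^{\sigma/r}}{CN}\Big).$$
The last expression increases with $N$, so we may replace $N$ in it by the fixed number $10rD_0$. Thus for large $\sigma_1$ we get $\mathcal D\leq-4D_0\sigma$ and $\mathcal D\geq4D_0\sigma$, respectively.

This proves the first statement. It gives $|w|\leq C\delta$ on $\{|z|\leq N^{-1/2}\}$, and the rest follows.
\end{proof}

\subsection{The second order estimate}

\begin{prop}\label{C2}
On $\{\sigma\leq\sigma_0+1\}$ it holds $C^{-1}\omega_0\leq\omega_u\leq C\omega_0$.
\end{prop}

\begin{proof}
Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\omega_0$ with respect to $\omega=\omega_u$, and $\Delta=\tr_\omega dd^c$. Put
$$T=\sum\lambda_i,\qquad\varphi(\lambda)=\lambda-1-\log\lambda,\qquad\Phi=\sum\varphi(\lambda_i),\qquad\bar\sigma=1+\sigma_+.$$
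By \eqref{twisted} and \eqref{ell}, $\sum\log\lambda_i\geq-C\bar\sigma$. Hence
\begin{align}\label{Phi}
0\leq\Phi\leq T-n+C\bar\sigma.
\end{align}
A bound for $\Phi$ bounds each $\lambda_i$ from above and below. So it suffices to prove $T\leq n+C$ on $\{\sigma\leq\sigma_0+1\}$.

\emph{Step-1. The Chern-Lu inequality.} Let $R_{ij}$ be the bisectional curvatures of $\mathbf{Gr}_N$ in the eigendirections, and let $\Ric_i$ be the Ricci curvatures of $\omega$ in these directions. The Chern-Lu inequality for the inclusion $X_{\rm reg}\to\mathbf{Gr}_N$ is
$$T\,\Delta\log T\geq\sum\nolimits_i\lambda_i\Ric_i-\sum\nolimits_{i,j}\lambda_i\lambda_jR_{ij}.$$
Suppose that $T\geq n$. Then $T\leq\sum\lambda_i^2\leq T\max\lambda_i\leq CT(1+\Phi)$. By \eqref{ricci} we have $\Ric_i\geq tN+((1-t)N-C)\lambda_i$, and therefore
$$\sum\lambda_i\Ric_i\geq NT-CT(1+\Phi).$$
Next, $0\leq R_{ij}\leq2$ and $\sum_jR_{ij}\leq N$. Write $\lambda_i=\lambda_i'+\lambda_i''$ with $\lambda_i'=\min(\lambda_i,2)$. Then $\lambda_i'^2\leq2\lambda_i-1+C\varphi(\lambda_i)$ and $\lambda_i''\leq C\varphi(\lambda_i)$. Thus
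$$\sum\lambda_i\lambda_jR_{ij}\leq N\sum\lambda_i'^2+4T\sum\lambda_i''\leq NT+N(T-n+C\Phi)+CT\Phi.$$
The terms $NT$ cancel. Since $N\leq Cn\leq CT$, we get from \eqref{Phi}
\begin{align}\label{CL}
\Delta\log T\geq-C_1(T-n+\bar\sigma)\quad\text{where }T\geq n.
\end{align}

\emph{Step-2. The maximum principle.} Put $A=C_1+2$, $A'=AD_0+1$ and
$$f=\log T-\frac1N(Au+A'\sigma).$$
For fixed $N$, the metric $\omega$ has bounded potential and its Ricci curvature is bounded below by a multiple of $-(\omega+\omega_0)$. Its volume density is in $L^2$ and has integrable logarithm. By \cite[Theorem 1.2]{CCHSTT}, such a metric dominates a positive multiple of $\omega_0$. So $T$ is bounded. By \eqref{ell}, $Au+A'\sigma\geq\sigma_+-C$. Hence $f$ attains its maximum at a point $x\in X_{\rm reg}$. We claim that $T(x)\leq n+C$.

We may assume $T(x)\geq n$. We have $-\Delta u/N\geq T-n-CT/N$ and $-\Delta\sigma\geq\tr_\omega\rho-CT$. Also $T/N\leq m+(T-n)/N$. So $\Delta f(x)\leq0$ and \eqref{CL} give
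\begin{align}\label{atmax}
T-n+\frac1N\tr_\omega\rho\leq C\bar\sigma\quad\text{at }x.
\end{align}
It remains to bound $\sigma(x)$, and we may assume $\sigma(x)\geq1$. By \eqref{atmax} and \eqref{Phi}, $\Phi\leq C\sigma$. Let $\mu$ be the mean of the $N-2m$ smallest $\lambda_i$. By convexity, $(N-2m)\varphi(\mu)\leq\Phi$, so $\mu\geq\exp(-1-C\sigma/N)$. By Proposition \ref{operator} (2),
$$\frac1N\tr_\omega\rho\geq C^{-1}\mu e^{\sigma/r}\geq C^{-1}e^{\sigma/(2r)}.$$
Comparing with \eqref{atmax}, we get $\sigma(x)\leq C$, and the claim follows.

Thus $f\leq\log n+C/N$ everywhere. On $\{\sigma\leq\sigma_0+1\}$ this gives $T\leq ne^{C/N}\leq n+C$.
\end{proof}

\subsection{Higher derivatives}

\begin{lem}\label{high}
If $k$ is large enough in terms of $l$, then
$$\|w\|_{C^l(X_{N_0}(q^\beta)\cap\{\sigma\leq\sigma_0-1\})}\leq N^{-l-1}.$$
In particular $w$ is bounded in $C^3$ on a fixed neighbourhood of $G_0$ in $\cK$.
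\end{lem}

\begin{proof}
Let $y\in X$ with $\sigma(y)\leq\sigma_0$, and use the standard affine chart of $\mathbf{Gr}_N$ centred at $y$. The quadratic map $Q$ has bounded norm, and $dQ_y$ has a bounded right inverse. By the implicit function theorem, $X$ is near $y$ the graph of a bounded holomorphic map on a ball in $T_y$, whose radius does not depend on $N$. Shrinking it by a fixed factor, we may assume that $\sigma\leq\sigma_0+1$ on the ball and that $\omega_0$ is uniformly equivalent to the Euclidean metric. The forms $\omega_0$, $\theta$ and $dd^cF$ have potentials which are smooth functions of $G$ with bounded derivatives. By the Cauchy estimates, their coefficients in these coordinates have partial derivatives bounded independently of $N$.

By \eqref{ricci} and Proposition \ref{C2}, Lemma \ref{bernstein} in the Appendix applies to $\omega_u$. Restrict its conclusion to $X_{N_0}(q^\beta)$, whose dimension is fixed, and use $dd^cu=N(\omega_u-\omega_0)+\theta$ and elliptic regularity there. We get
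$$\|w\|_{C^{2l}(X_{N_0}(q^\beta)\cap\{\sigma\leq\sigma_0-1/2\})}\leq N^{c},$$
where $c$ depends only on $l$. On the same set $|w|\leq CN^{1-k}$ by Proposition \ref{C0}. By interpolation, the $C^l$-norm on $\{\sigma\leq\sigma_0-1\}$ is $O(N^{(c+1-k)/2})$, and we fix $k>c+2l+3$. The last statement follows because the Gram map of $V^{2m}$ has the smooth section $G\mapsto G^{1/2}$ near $G_0$.
\end{proof}

\subsection{The estimate at the centre}

\begin{prop}\label{strict}
For large $N$ we have $\sup|v|/W<1$.
\end{prop}

\begin{proof}
Suppose not. Take a sequence $N\to+\infty$ with $\sup|v|/W=1$, along which $\beta$ and $\tau$ converge. At a point where $|v|\geq\frac78W$, Proposition \ref{C0} gives $W\leq C\delta(1+\sqrt N|z|)$. By the definition of $W$, this forces $\sqrt N|z|\leq C$.

For a function $f$ on $\cK$ put $\tilde f(x)=\delta^{-1}f(G_0+x/\sqrt N)$. Then $|\tilde v|\geq\frac78$ at some point of a fixed ball, and $|\tilde w|\leq C(1+|x|^2)$ for $|x|\leq\sqrt N/C$. By \eqref{M-eq} and Lemma \ref{high}, equation \eqref{aux} takes the form
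$$a_N^{ij}\tilde w_{ij}+N^{-1/2}c_N^i\tilde w_i-x\cdot D\tilde w+t\tilde w=2\tau\tilde\ell-\tilde E.$$
The coefficients $a_N^{ij}$, $c_N^i$ are averages of derivatives of $\mathcal E$ along the segment from $\hat u$ to $\hat u+w$. They are bounded in $C^1$, and $a_N^{ij}\to a^{ij}(G_0)$ on compact sets. By \eqref{error}, $\tilde E\to0$ in $C^1$. By the Schauder estimates, a subsequence of $\tilde w$ converges in $C^2_{\rm loc}$ to a function $w_\infty$ of at most quadratic growth, and
$$(\mathcal O+t)w_\infty\ \text{ is affine},\qquad\mathcal O=a^{ij}(G_0)\partial_i\partial_j-x\cdot D.$$
The Ornstein-Uhlenbeck operator $\mathcal O$ is symmetric for a Gaussian measure, and the Hermite polynomials of degree $d$ are eigenfunctions with eigenvalue $-d$. Since $t\leq1$, pairing with them shows that $w_\infty$ is orthogonal to those of degree $d\geq2$. So $w_\infty$ is affine, and $\tilde\ell\to w_\infty$. Hence $\tilde v=\tau(\tilde w-\tilde\ell)\to0$ locally uniformly, a contradiction.
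\end{proof}

\section{The existence theorem}

\begin{proof}[Proof of Theorem \ref{expansion}]
We may assume $l\geq3$. Fix a large $N$. Identify $X_N(q^\beta)$ with $X_N(q)$ by $e^\beta$, which commutes with ${\rm O}(N)$ and with conjugation. Let $\mathcal B$ be the closed unit ball of the space of invariant $L^\infty$-functions on $X_N(q)$, and put $\Omega=\{|\beta|\leq\beta_0\}\times\mathcal B$. For $(\beta,\phi)\in\Omega$, let $w$ solve \eqref{aux} on $X_N(q^\beta)$ with $v=\phi W$. Define
$$\mathcal T(\beta,\phi)=\Big(\beta-L^{-1}(\hat b+2\ell'),\ \frac{w-\ell}W\Big).$$

We check that $\mathcal T$ is continuous and has precompact image. Under the identification, the reference forms differ by $dd^c$ of smooth functions, and $\sigma$ changes by bounded functions. These, and the bounded function $1/W$, depend continuously on $\beta$ in the uniform norm. The densities in \eqref{aux-MA} lie between $e^{-C(1+\sigma_+)}$ and $e^{C(1+\sigma_+)}$, up to factors depending only on $N$. By Lemma \ref{fano} and dominated convergence, they depend continuously on $(\beta,\phi)$ in $L^2$. By the comparison principle the solutions are uniformly bounded, so they form a precompact set in $L^2$. On such a set, $L^2$-convergence implies uniform convergence \cite[Proposition 3.3]{EGZ}. This gives precompactness, and continuity then follows from uniqueness.

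Suppose that $(\beta,\phi)=\tau\mathcal T(\beta,\phi)$ with $\tau\in[0,1]$. Then \eqref{homotopy} holds, and $\|\phi\|_{L^\infty}<1$ by Proposition \ref{strict}. As $\hat b=b(q^\beta)+O(1/N)$, the inequalities \eqref{beta0} and \eqref{ell} give $|\beta|\leq\frac14|\beta|+C/N$. So $\beta=O(1/N)$, and $(\beta,\phi)\notin\partial\Omega$. By the Leray-Schauder theorem, $\mathcal T$ has a fixed point $(\beta_N,\phi)$.

At the fixed point $\tau=t=1$ and $\hat b+2\ell'=0$. So $F$ in \eqref{twisted} is constant, and $u=\hat u+w$ solves \eqref{KE-u}. The estimate \eqref{exp-eq} follows from Lemma \ref{high}.
\end{proof}

\section{Totally geodesic submanifolds}

We now fix a closed connected Riemannian manifold $(M,g)$ and $l\in\mathbb N$. We say that a real manifold is \emph{presented} by some equations if it is a connected component of their real zero set, and they vanish transversally along it.

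\subsection{A presentation by quadrics}
The use of polynomial approximation in the next lemma goes back to Nash \cite{N1}. The two Grassmannians account for the normal bundle of $M$. Below, the sign $\mp$ is $-$ for $\nu=1$ and $+$ for $\nu=2$.

\begin{lem}\label{present}
There are integers $\kappa<p_0$, a finite $\mathbb F_2$-vector space $J_0$, quadratic forms $f_1,\dots,f_c$ on $\R^{J_0}$ with $c\geq1$, and linear maps $a_\nu:\R^{J_0}\to\Mat_{(p_0\mp1)\times p_0}(\R)$, $\nu=1,2$, such that the equations
$$f_i(\zeta)=0,\qquad a_\nu(\zeta)|_{\Lambda_\nu}=0,\qquad([\zeta],\Lambda_1,\Lambda_2)\in\mathbb P(\R^{J_0})\times\Gr(\kappa,\R^{p_0})^2,$$
present a copy of $M$. On it $\sum_{\alpha\neq0}|\zeta_\alpha|<|\zeta_0|$, and a constant multiple of the pull-back of the round metric of $\mathbb P(\R^{J_0})$ is as close to $g$ in $C^l$ as we wish.
\end{lem}

\begin{proof}
\emph{Step-1. Smooth equations.} Take $\kappa>\dim M+1$. The ring $\widetilde{KO}(M)$ is nilpotent, so by iteration we can solve
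$$s+(\kappa^2+(\kappa-1)^2)s^2=\dim M-[TM],\qquad s\in\widetilde{KO}(M).$$
Put $s_1=\kappa s$ and $s_2=-(\kappa-1)s$. Choose real vector bundles $S_\nu$ of rank $\kappa$ and $S'_\nu$ of rank $\kappa\mp1$, both with reduced class $s_\nu$. The reduced class of $\Hom(S_\nu,S'_\nu)$ is $(2\kappa\mp1)s_\nu+s_\nu^2$, and these two classes add up to $\dim M-[TM]$. Embed $(M,g)$ isometrically in $\R^d$ by \cite{N2}. After enlarging $d$, the normal bundle is
$$\R^e\oplus\Hom(S_1,S'_1)\oplus\Hom(S_2,S'_2).$$
For large $p_0$ we have $S_\nu\subset M\times\R^{p_0}$ and $S_\nu^\perp\oplus S'_\nu\cong M\times\R^{p_0\mp1}$. Identify a tubular neighbourhood of $M$ with the normal bundle. At the normal vector $(\phi_0,\phi_1,\phi_2)$ put
$$a_0=\phi_0\in\R^e,\qquad a_\nu={\rm Id}\oplus\phi_\nu:S_\nu^\perp\oplus S_\nu\to S_\nu^\perp\oplus S'_\nu.$$
The equations $a_0(\xi)=0$, $a_\nu(\xi)|_{\Lambda_\nu}=0$ define the graph of $(S_1,S_2)$ over $M$. They are transversal: the variation of $\Lambda_\nu$ gives $\Hom(S_\nu,S_\nu^\perp)$, and that of $\phi_\nu$ gives $\Hom(S_\nu,S_\nu')$. Replace $a_0,a_1,a_2$ by polynomial maps which are $C^{l+2}$-close to them near $M$. The new equations present a copy of $M$ on which $|d\xi|^2$ is close to $g$.

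\emph{Step-2. Quadratic equations.} Let $d_0\geq2$ bound the degrees, and let $\varepsilon>0$ be small. Introduce variables $\zeta_\alpha$ for the multi-indices with $|\alpha|\leq d_0$. For each $\alpha$ with $|\alpha|\geq2$ choose a decomposition $\alpha=\alpha'+\alpha''$ into non-zero multi-indices, and take the quadric $\zeta_0\zeta_\alpha-\zeta_{\alpha'}\zeta_{\alpha''}$. In the chart $\zeta_0=1$ these cut out transversally the copy $\zeta_\alpha=(\varepsilon\xi)^\alpha$ of $\R^d$. On it, $a_0,a_1,a_2$ are restrictions of linear maps in $\zeta$. Add the components of $\zeta_0a_0(\zeta)$ to the list of quadrics. Finally add further variables $\zeta'$, with quadrics $\zeta_0\zeta'$, until the number of variables is a power of $2$, and index them by $J_0$, keeping the index $0$. On $M$ the round metric is $\varepsilon^2(|d\xi|^2+O(\varepsilon^2))$ in $C^l$, and $\zeta_\alpha=O(\varepsilon)$ for $\alpha\neq0$.
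\end{proof}

\subsection{Balancing}
The system of Lemma \ref{present} need not be stable. We make it a small perturbation of a stable and balanced system in many more variables.

Let $p$ be a large power of $2$, and let $J\supset J_0$ be an $\mathbb F_2$-vector space with $2p^2$ elements. Put
$$V=\C^J\oplus\Mat_{p\times\kappa}(\C)\oplus\Mat_{p\times\kappa}(\C)\ni(x,v^1,v^2),$$
so that $\mathbf{Gr}_1=\mathbb P(\C^J)\times\Gr(\kappa,p)^2$. Let $\zeta$ denote the projection of $x$ to $\C^{J_0}$. Let $\mathsf b(\zeta)$ be an upper triangular matrix of size $p-p_0$ with diagonal entries $\zeta_0/\sqrt{2(p-p_0)}$, with each $\zeta_\alpha/\sqrt2$, $\alpha\neq0$, in one position above the diagonal, and with all other entries zero. Choose a linear isometry
$$\R^J\cong\Mat_{(p-1)\times p}(\R)\oplus\Mat_{(p+1)\times p}(\R),\qquad x\mapsto(x^1,x^2),$$
which on $\R^{J_0}$ is given by the block matrices $x^\nu={\rm diag}(0,\mathsf b(\zeta))$.

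For $\gamma\in J$ let $T_\gamma$ be the translation operator on $\R^J$. For a character $\psi$ of $J$ let $Z_\psi$ be multiplication by $\psi$. The orthogonal matrices $T_\gamma Z_\psi$ form an orthogonal basis of the matrix algebra. They commute up to sign, and $T_\gamma Z_\psi$ is symmetric or skew according as $\psi(\gamma)=1$ or $-1$. Choose $\gamma_1,\dots,\gamma_c$ in distinct non-zero cosets of $J_0$, and a character $\psi_0\neq1$ which is trivial on $J_0$ and on all $\gamma_i$. For small $\eta\in\R$ let $q_\eta$ consist of
\begin{align}
&x^tT_\gamma x,&&\gamma\in J\setminus J_0,\label{q1}\\
&x^tT_{\gamma_i}(I-Z_{\psi_0})x+\eta f_i(\zeta),&&i=1,\dots,c,\label{q2}\\
&\text{the entries of }\big(x^\nu+\eta\,{\rm diag}(a_\nu(\zeta),0)\big)v^\nu,&&\nu=1,2.\label{q3}
\end{align}

\begin{lem}\label{stable}
At $\eta=0$ the system $q_\eta$ is stable and balanced. For $\eta\neq0$ it presents the copy of $M$ given by Lemma \ref{present} and the inclusions $\R^{J_0}\subset\R^J$, $\R^{p_0}\subset\R^p$.
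\end{lem}

\begin{proof}
Let $\eta=0$. The span $\Sigma$ of \eqref{q1} and \eqref{q2} has the orthogonal basis $T_\gamma$ ($\gamma\notin J_0$), $T_{\gamma_i}Z_{\psi_0}$, and these matrices have square $I$. The forms $(x^\nu v^\nu)_{ij}$ are orthogonal to $\Sigma$ and to each other, and have equal norms. The square of the matrix of $(x^\nu v^\nu)_{ij}$ is $\frac14$ times the projection to the $i$-th row of $x^\nu$ and the $j$-th column of $v^\nu$. Hence $\sum A_i^2$ is a scalar on each of the three summands of $V$, and the system is balanced.

Let $(\xi_0,\xi_1,\xi_2)\in\mathfrak h$ preserve the span. Then $\xi_0$ lies in the stabilizer of $\Sigma$. This stabilizer is normalized by all $T_\gamma Z_\psi$, so it is spanned by some of these matrices. Suppose that $P=T_{\gamma'}Z_\psi\neq I$ belongs to it. Then $AP\in\Sigma$ whenever $A\in\Sigma$ and $AP$ is symmetric. There are three cases.
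\begin{itemize}
\item If $\psi\neq1$, take $A=T_\gamma$ with $\gamma\notin J_0$, $\psi(\gamma+\gamma')=1$ and $\gamma+\gamma'\notin\{\gamma_1,\dots,\gamma_c\}$. This is possible since $p$ is large.
\item If $\psi=1$ and $\gamma'\notin J_0$, take $A=T_{\gamma'}$, so that $AP=I$.
\item If $\psi=1$ and $\gamma'\in J_0\setminus\{0\}$, take $A=T_{\gamma_1}Z_{\psi_0}$, so that $AP=T_{\gamma_1+\gamma'}Z_{\psi_0}$.
\end{itemize}
In each case $AP$ is symmetric and not in $\Sigma$. So $\xi_0$ is a scalar. Then $(x^\nu\xi_\nu v^\nu)_{ij}$ must be a multiple of $(x^\nu v^\nu)_{ij}$, and $\xi_\nu$ is a scalar too.

Let $\eta\neq0$. The equations hold on $M$, where $x=\zeta$. Consider a tangent vector $(\dot x,\dot v^1,\dot v^2)$ killed by their differentials. By \eqref{q1}, $\dot x$ is orthogonal to $T_\gamma\zeta$ for all $\gamma\notin J_0$. These vectors span $\R^{J\setminus J_0}$, because $\sum_{\alpha\neq0}|\zeta_\alpha|<|\zeta_0|$. So $\dot x\in\R^{J_0}$. As $\mathsf b(\zeta)$ is invertible, \eqref{q3} shows that the last $p-p_0$ rows of $\dot v^\nu$ vanish. As $Z_{\psi_0}\zeta=\zeta$, what remains are the linearized equations of Lemma \ref{present}. So the vector is tangent to $M$. We have added as many equations as dimensions, hence the equations are transversal.
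\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
\emph{Step-1. A singular variety.} Up to a constant factor, $\omega_0$ on $\mathbf{Gr}_1$ is the Fubini-Study metric of $\mathbb P(\C^J)$ plus $\frac1{2p}$ times the Pl\"ucker metrics of the two Grassmannians. The pull-backs to $M$ of these three metrics do not depend on $p$ or $\eta$. So for large $p$, the metric induced on $M$ by a constant multiple of $\omega_0$ is close to $g$. Now take $\eta\neq0$ small. By Lemmas \ref{balance} and \ref{stable}, $q=q_\eta^\beta$ is stable and balanced for some small $\beta$. It presents $e^{-\beta}M$, whose induced metric is still close to $g$. By transversality, $\sigma$ is finite on this compact set.

Apply Theorem \ref{expansion}, with $l+2$ in place of $l$ and with $R$ large. For large $N$ we obtain a K\"ahler-Einstein variety $Y=X_N(q')$, where $q'=q^{\beta_N}$, and a copy $M'\subset X_1(q')\cap Y_{\rm reg}$ of $M$ presented by $q'$. After scaling, the K\"ahler-Einstein metric induces on $M'$ a metric $C^l$-close to $g$. Fix such an $N$, and let $\Lambda=\{\pm1\}^N\subset{\rm O}(N)$.

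\emph{Step-2. $Y$ has no non-zero $\Lambda$-invariant holomorphic vector field.} Let $\mathcal C^s\subset\mathcal C$ be the open subset which is a principal $\mathbb G$-bundle over $Y$. For large $N$ its complement has codimension at least $3$, and $\mathcal C$ is Cohen-Macaulay. So $H^1(\mathcal C^s,\mathcal O)=0$ and $\mathcal O(\mathcal C^s)=\mathcal O(\mathcal C)$. By the Atiyah sequence, a $\Lambda$-invariant vector field on $Y$ lifts to a $\mathbb G\times\Lambda$-invariant derivation of $\mathcal O(\mathcal C)$. As $\mathbb G$ contains the scalars, this derivation is linear. Hence it is given by $(\xi^{(1)},\dots,\xi^{(N)})\in\mathfrak h^N$, and all $\xi^{(j)}$ preserve the span of $q'$ and act on it in the same way. By stability each $\xi^{(j)}$ is a triple of scalars. The system contains forms quadratic in $x$ and forms bilinear in $(x,v^\nu)$, so the action on the span determines the triple. Thus the $\xi^{(j)}$ are equal, and the derivation is tangent to the $\mathbb G$-orbits.

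\emph{Step-3. Smoothing.} After a linear change of coordinates in each summand of $V$, the equations of $Y$ coming from \eqref{q3} are $\sum_jx_j^\nu v_j^\nu=0$. They define a projective bundle over $\Gr(\kappa,pN)^2$, which is smooth. The other equations lie in the linear system of all $\sum_jh_j(x_j)$, with $h_1,\dots,h_N$ arbitrary quadratic forms on $\C^J$. This system is base point free and its members are $\Lambda$-invariant. By Bertini's theorem, there are real perturbations of these equations, tending to zero, which define smooth Fano manifolds $Y_i$.

By \emph{Step-2} and Lemma \ref{smoothing} in the Appendix, $Y_i$ has for large $i$ a unique $\Lambda$-invariant K\"ahler-Einstein metric with $\lambda=N$, and these converge smoothly to the metric of $Y$ on compact subsets of $Y_{\rm reg}$. By uniqueness, complex conjugation is an isometry of $Y_i$. The submanifold $\mathbf{Gr}_1\subset\mathbf{Gr}_N$ is a component of the fixed set of $(1,-1,\dots,-1)\in\Lambda$. By transversality, the real locus of $Y_i\cap\mathbf{Gr}_1$ has a component $M_i$ which converges smoothly to $M'$. It is a component of the fixed set of a group of isometries, so it is totally geodesic. Take $X=Y_i$ with $i$ large, and rescale its metric.

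If $M$ is stably parallelizable, we may take its normal bundle in $\R^d$ to be trivial. Then we omit the Grassmannians, $a_1,a_2$ and \eqref{q3} throughout. The same proof applies with $V=\C^J$, and $X$ is a complete intersection of quadrics.
\end{proof}

\section{Appendix: Two Lemmas}

\subsection{Derivative estimates in large dimension}
The next lemma is Calabi's third order estimate followed by the Bernstein method, in the local form of \cite{PSS,SW}. We include the proof because the dependence on the dimension matters.

\begin{lem}\label{bernstein}
Let $N\geq2$, and let $g$ be a K\"ahler metric on the ball of radius $1/N$ in $\C^n$, with $n\leq N^2$ and $N^{-1}I\leq(g_{i\bar j})\leq NI$. Suppose that $\Ric(g)=ag+\psi$, where $a$ is a constant, $|a|\leq N$, and the partial derivatives of order $\leq l+2$ of the coefficients of $\psi$ are bounded by $N^2$. Then the derivatives of $g$ of order $\leq l$ at the origin are bounded by $N^c$, where $c$ depends only on $l$.
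\end{lem}

\begin{proof}
Write $P,P'$ for powers of $N$ whose exponents depend only on $l$, and put $\Delta=g^{p\bar q}\partial_p\partial_{\bar q}$. A sum over a bounded number of indices costs a factor $P$. Suppose that $U_0,U_1,U_2\geq0$ satisfy on a ball of radius $s\geq1/P$
\begin{align}\label{scheme}
\begin{aligned}
&U_0\leq P,&&\Delta U_0\geq U_1/P-P,&&|DU_0|^2\leq PU_1,\\
&&&\Delta U_1\geq U_2/P-P(1+U_1^{3/2}),&&|DU_1|^2\leq PU_1U_2.
\end{aligned}
\end{align}
Put $f=(A+U_0)U_1$. The cross term in $\Delta f$ is at most $P'U_1\sqrt{U_2}$. If $A$ is a large power of $N$, it is absorbed by $AU_2/P+U_1^2/(2P)$, and we get $\Delta f\geq f^2/P'-P'$. The maximum principle for $(s^2-|x|^2)^2f$ now gives $U_1\leq P'$ on the ball of radius $s/2$.

The equation for $g$ is
\begin{align}\label{g-eq}
\Delta g_{i\bar j}=g^{p\bar q}g^{k\bar s}\partial_pg_{i\bar s}\partial_{\bar q}g_{k\bar j}-ag_{i\bar j}-\psi_{i\bar j}.
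\end{align}
Let $\Psi=g^{-1}\partial g$. Calabi's identity has the form
$$\Delta|\Psi|_g^2=|\nabla\Psi|_g^2+|\bar\nabla\Psi|_g^2+\Ric*\Psi*\Psi+\nabla\Ric*\Psi,$$
where $*$ denotes a contraction, and $\nabla\Ric=\partial\psi+\Psi*\psi$. With \eqref{g-eq}, this shows that \eqref{scheme} holds for $U_0=\sum g_{i\bar i}$, $U_1=|\Psi|_g^2$ and $U_2=|\nabla\Psi|_g^2+|\bar\nabla\Psi|_g^2$. So $|Dg|\leq P$ on a smaller ball. Suppose that $|D^ig|\leq P$ for $i\leq j$, where $j\geq1$. Differentiating \eqref{g-eq} gives
$$|\Delta D^jg|\leq P(1+|D^{j+1}g|),\qquad|\Delta D^{j+1}g|\leq P(1+|D^{j+1}g|^2+|D^{j+2}g|).$$
Hence \eqref{scheme} holds for $U_i=|D^{j+i}g|^2$, and we conclude by induction.
\end{proof}

\subsection{Equivariant smoothings}
When $\Lambda$ is trivial, the following is known from \cite{LWX,SSY}. The equivariant version follows from the same theory and Luna's criterion. Here all Einstein constants are normalized to the same value.

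\begin{lem}\label{smoothing}
Let $(Y_s)_{s\in B}$ be a flat algebraic family of Gorenstein $\mathbb Q$-Fano varieties over a smooth base, with a fibrewise action of a finite group $\Lambda$. Suppose that $Y_0$ has a $\Lambda$-invariant K\"ahler-Einstein metric $\omega$ and no non-zero $\Lambda$-invariant holomorphic vector field. Let $s_i\to0$ with $Y_{s_i}$ smooth. Then for large $i$ there is a unique $\Lambda$-invariant K\"ahler-Einstein metric $\omega_i$ on $Y_{s_i}$, and $\omega_i\to\omega$ smoothly on compact subsets of the regular locus of $Y_0$.
\end{lem}

\begin{proof}
Two K\"ahler-Einstein metrics are joined by a unique geodesic, which is generated by a holomorphic vector field \cite{BM,BBEGZ}. So a $\Lambda$-invariant K\"ahler-Einstein metric is unique when there is no non-zero $\Lambda$-invariant vector field.

The variety $Y_0$ is K-polystable \cite{Be}. We use the following facts on K-moduli \cite{LWX,ABHX,Xu}. K-semistability is open in families. For a sufficiently divisible $d$, the K-semistable varieties with the Hilbert polynomial of $Y_0$, embedded by $|-dK|$, form a locally closed subscheme of a Hilbert scheme. It has a separated good quotient by the projective linear group $\mathbf G$, and its closed orbits are the K-polystable varieties. Let $\mathcal Z$ be the preimage of an affine neighbourhood of $[Y_0]$ in the quotient. It is affine.

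Embed the family $\Lambda$-equivariantly near $0$. Then $\Lambda$ maps to $\mathbf G$, and $Y_s$ gives a fixed point $x_s\in\mathcal Z^\Lambda$. Let $\mathbf G'$ be the centralizer of $\Lambda$. By Luna's criterion \cite{Lu}, a point of $\mathcal Z^\Lambda$ has closed $\mathbf G$-orbit if and only if it has closed $\mathbf G'$-orbit. By assumption, the stabilizer of $x_0$ in $\mathbf G'$ is finite. So $x_0$ is a stable point for $\mathbf G'$. The stable locus is open and saturated, and $\mathbf G'$ acts properly on it. Hence for large $i$, $Y_{s_i}$ is K-polystable and has no non-zero $\Lambda$-invariant vector field. It has a K\"ahler-Einstein metric $\omega_i$ by \cite{CDS,Ti}, which can be taken $\Lambda$-invariant by \cite{BM}.

The $L^2$-product of $\omega_i$ on $H^0(Y_{s_i},-dK)$ is $\Lambda$-invariant. So there is $g_i\in\mathbf G'$ such that $g_ix_{s_i}$ is the embedding by an orthonormal basis. By \cite{DS}, a subsequence of $g_ix_{s_i}$ converges to the Hilbert point $x_\infty$ of a K\"ahler-Einstein $\mathbb Q$-Fano variety, and the metrics converge smoothly on its regular locus. Since the quotient is separated, $x_\infty$ lies over $[Y_0]$, so $x_\infty\in\mathcal Z^\Lambda$. Every $\mathbf G'$-invariant function takes the same value at $x_\infty$ and at $x_0$, so $x_\infty$ is stable. By properness, a subsequence of $g_i$ converges. Along it, $\omega_i$ converges to a $\Lambda$-invariant K\"ahler-Einstein metric on $Y_0$, which must be $\omega$. As this applies to every subsequence, the whole sequence converges.
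\end{proof}

\end{document}
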